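# Spacetime bounds and Gaussian asymptotics for the one-dimensional defocusing wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $u_{tt}-u_{xx}+|u|^{p-1}u=0$ for all $p>1$ and for large real or complex data. Every finite energy solution satisfies $\iint|u|^{2p+2}\,dx\,dt\le C_pE^2$, and the exponent $2p+2$ is optimal. For localized data we prove
$$\int|u|^{p+1}dx\lesssim t^{-\frac{p-1}{p+3}}(\log t)^{-\frac{p+1}{p+3}},$$
and we show that the rescaled energy density converges to an explicit Gaussian in rapidity, the profile of Landau's hydrodynamics. The limit is nonzero, and the decay rate is sharp including the logarithm, for every complex solution with nonzero charge.

## 1. Introduction

Fix $p>1$ and consider real or complex solutions of
$$u_{tt}-u_{xx}+|u|^{p-1}u=0,\qquad (t,x)\in\mathbb R^2. \tag{1.1}$$
Write $F=|u|^{p+1}/(p+1)$ and $z\cdot z'=\operatorname{Re}\bar zz'$. The energy and momentum are
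$$E=\int\Big(\tfrac12|u_t|^2+\tfrac12|u_x|^2+F\Big)dx,\qquad P=\int u_t\cdot u_x\,dx .$$

Campos, Murphy and Scarpelli [1] proved scattering in a weighted space when the cubic nonlinearity is multiplied by a compactly supported repulsive coefficient. Their work is motivated by (1.1) itself, whose solutions do not scatter to free waves. The best known results for (1.1), all stated for real solutions, are the following.

* Lindblad and Tao [2] proved that the average of $\|u(t)\|_\infty$ over any time interval of length $T$ is at most $c_{E,p}(T)$, where $c_{E,p}(T)\to0$. They note that a quantitative form of their proof would involve the inverse tower function. They ask for polynomial decay, and they ask what the solution scatters to.
* Wei and Yang [3] proved $\|u(t)\|_\infty\to0$ for finite energy solutions, with no rate. Under the assumption (1.4) below they proved $\|u(t)\|_\infty\lesssim t^{-(p-1)/((p+1)^2+4)}$. They note that the asymptotic behaviour is unknown even for small data.
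* Shen [4] proved that almost all the energy moves near the light cone, and that every light cone eventually contains some energy.

### New results

**Theorem 1.** Every finite energy solution of (1.1) satisfies
$$\iint_{\mathbb R^2}\Big(|u|^{2p+2}+|u_t+u_x|^2|u_t-u_x|^2\Big)dx\,dt\le C_p\,(E^2-P^2). \tag{1.2}$$
Consequently $\int_{\mathbb R}\|u(t)\|_\infty^{2p+4}dt\le C_pE^3$, and for all $t_0$ and all $T>0$,
$$\frac1T\int_{t_0}^{t_0+T}\|u(t)\|_\infty\,dt\le C_p\Big(\frac{E^3}{T}\Big)^{\frac1{2p+4}}. \tag{1.3}$$
There is a real finite energy solution that lies in no space $L^q(\mathbb R^2)$ with $q<2p+2$.

Thus (1.1) obeys a global Strichartz-type estimate, although the linear equation has no dispersion. Estimate (1.3) is the Lindblad–Tao theorem with a polynomial rate, uniformly on the energy class.

For the second theorem, put
$$\kappa=\frac4{p+3},\qquad \gamma=2-\kappa=\frac{2(p+1)}{p+3},\qquad D=\frac{1-\kappa}{\kappa}=\frac{p-1}4,\qquad G(s,y)=\frac{e^{-y^2/(4Ds)}}{\sqrt{4\pi Ds}}.$$
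Inside the forward light cone write $t=\tau\cosh y$, $x=\tau\sinh y$ and $\tau=e^s$. Define
$$\rho(s,y)=\tau^\gamma\Big(\frac{|u_s|^2+|u_y|^2}{2\tau^2}+F\Big).$$
The bracket is the energy density seen by an observer moving along a ray from the origin.

**Theorem 2.** Suppose that
$$\int(1+|x|)\big(|u_t|^2+|u_x|^2+|u|^{p+1}\big)(0,x)\,dx<\infty, \tag{1.4}$$
and let $Q=\int\operatorname{Im}(\bar uu_t)\,dx$ be the charge. There is a constant $N\ge|Q|$, depending on $u$, with the following properties. Put $\mathcal A=\gamma^{-1}\big(N/\sqrt{\pi(p-1)}\big)^\gamma$.

**(a) Decay.** For all $t\ge2$,
$$\int|u(t,x)|^{p+1}dx\le C\,t^{-\frac{p-1}{p+3}}(\log t)^{-\frac{p+1}{p+3}}.$$

**(b) Gaussian profile.** For every $\varphi\in C_c(\mathbb R)$,
$$\lim_{s\to\infty}\int s^{\gamma/2}\rho(s,\xi\sqrt s)\,\varphi(\xi)\,d\xi=\frac1\gamma\int\big(NG(1,\xi)\big)^\gamma\varphi(\xi)\,d\xi .$$

**(c) Strong interior asymptotics.** There is a set $\Sigma\subset(1,\infty)$ of density one such that, as $\sigma\to\infty$ in $\Sigma$,
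$$\sigma^{\gamma/2}\rho(\sigma+s,y)\to\mathcal A\quad\text{in }L^1_{\rm loc}(\mathbb R^2_{s,y}).$$
The part of the left side that comes from $|u_y|^2$ tends to zero in $L^1_{\rm loc}$.

**(d) Exact constant.** As $T\to\infty$ with $\log T\in\Sigma$,
$$\frac1T\int_T^{2T}t^{\frac{p-1}{p+3}}(\log t)^{\frac{p+1}{p+3}}\int|u|^{p+1}dx\,dt\ \longrightarrow\ \gamma\mathcal A\int_{-1}^1(1-\xi^2)^{-\gamma/2}d\xi .$$

In particular, (a) is sharp whenever $Q\neq0$. This holds on an open dense set of complex data.

In these senses the comoving energy density is asymptotic to $\gamma^{-1}\big(NG(\log\tau,y)/\tau\big)^\gamma$. At leading order it depends on the data only through $N$. This is the Gaussian law that Landau [5] found for a relativistic perfect fluid expanding into vacuum, here with squared sound speed $(p-1)/(p+3)$.

The power of $t$ in (a) is implicit in the weighted flux estimates of [3]. The logarithm, the profile and the lower bounds are new.

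**What is not proved.** For real solutions $Q=0$. Theorem 2 applies to them, but we do not decide whether $N$ can be positive in that case. We also do not determine the phase of the oscillations or the optimal pointwise decay rate of $\|u(t)\|_\infty$.

### Methods and credit

In one dimension the stress tensor is the Hessian of a potential $\Psi$. If $\Psi$ were convex, its Monge–Ampère mass would give a spacetime estimate, as in Serre's compensated integrability [6]. In general $\Psi$ is not convex. We show that it differs from a convex function by at most a maximal function of $|u|^2$, and that this is enough.

For Theorem 2 we write the conservation laws as a damped wave system with absorption. We then use a multiplier modelled on the relative entropy method of Dafermos and DiPerna, and identify the limit by Stein's method [7].

Both proofs combine the stress tensor with the identity for $\Box|u|^2$, as in [2, 3].

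## 2. Preliminaries

Let $\Box=\partial_t^2-\partial_x^2$ and
$$T_{00}=\tfrac12|u_t|^2+\tfrac12|u_x|^2+F,\qquad T_{01}=u_t\cdot u_x,\qquad T_{11}=T_{00}-2F.$$
Then
$$\partial_tT_{00}=\partial_xT_{01},\qquad \partial_tT_{01}=\partial_xT_{11}. \tag{2.1}$$
The identity $\frac12\Box|u|^2=|u_t|^2-|u_x|^2-(p+1)F$ is equivalent to
$$T_{11}=(1-\kappa)T_{00}+\kappa|u_x|^2+\tfrac\kappa4\Box|u|^2. \tag{2.2}$$

We use the following standard facts (see [2, 3]; the proofs are the same for complex $u$). Finite energy solutions are global and bounded. Along every light ray,
$$\int\Big(\tfrac12|u_t\pm u_x|^2+F\Big)(t,x_0\pm t)\,dt\le E. \tag{2.3}$$
Data in $C_c^\infty$ give $C^2$ solutions and are dense in the energy space. Solutions depend continuously on the data in local energy norms. This justifies all the multiplier identities below for finite energy solutions.

Notation introduced within Section 3 or Section 4 is local to that section.

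## 3. Proof of Theorem 1

In this section constants depend only on $p$. By approximation and Fatou's lemma, it suffices to prove (1.2) for nonzero $C_c^\infty$ data. Define
$$\Psi(t,x)=\int_{-\infty}^x(x-x')\,T_{00}(t,x')\,dx'.$$
By (2.1), $\Psi_{xx}=T_{00}$, $\Psi_{tx}=T_{01}$ and $\Psi_{tt}=T_{11}$. These three relations are preserved by translations, reflections and Lorentz boosts. Since $T_{00}\pm T_{01}\ge0$, the gradient $(\Psi_t,\Psi_x)$ takes values in
$$\mathcal K=\{(q_0,q_1):0\le q_1\pm q_0\le E\pm P\},\qquad |\mathcal K|=\tfrac12(E^2-P^2).$$

A *null rectangle* is a closed rectangle whose sides lie on light rays. Let $\mathcal Mf(z)$ be the supremum of the averages of $|f|$ over null rectangles containing $z$. Set
$$H=\big(\mathcal M(|u|^{p+1})\big)^{2/(p+1)}.$$
Then $H>0$ and $|u|^2\le H\le\|u\|_\infty^2$. This definition is invariant under the same symmetries.

For $w=(t,x)$ write
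$$[w]=|t^2-x^2|^{1/2},\qquad \delta_wf(z)=f(z+w)+f(z-w)-2f(z).$$
Finally put $\alpha=\frac{p-1}{2(p+1)}$, so that $|u||\nabla u|\lesssim T_{00}^{1-\alpha}$.

### 3.1. The potential is almost convex

**Lemma 3.1.** Let $W:\{t>0\}\to[0,1]$ be locally Lipschitz, with bounded support contained in $\{|x|\le t\}$. Suppose $|\nabla(W^\alpha)|\le C_0/t$. Then
$$\iint W\,T_{11}\ge\frac{1-\kappa}2\iint W\,T_{00}-C(p,C_0)\,H(0).$$

*Proof.* Let $\ell=H(0)^{-(p-1)/4}$ and $\widetilde W=\min\{1,(t/\ell-1)_+\}^{1/\alpha}\,W$. The function $W-\widetilde W$ is supported in $\{|x|\le t\le2\ell\}$. This triangle lies in a null rectangle of area $8\ell^2$ that contains $0$. Since $T_{11}=T_{00}-2F$ and $\ell^2H(0)^{(p+1)/2}=H(0)$,
$$\iint(W-\widetilde W)\,T_{11}\ge\iint(W-\widetilde W)\,T_{00}-CH(0).$$

We also have $|\nabla\widetilde W|\lesssim t^{-1}\widetilde W^{1-\alpha}$. By (2.2), one integration by parts and Young's inequality,
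$$\begin{aligned}\iint\widetilde WT_{11}&\ge(1-\kappa)\iint\widetilde WT_{00}-C\iint t^{-1}(\widetilde WT_{00})^{1-\alpha}\\&\ge\frac{1-\kappa}2\iint\widetilde WT_{00}-C\iint_{t\ge\ell,\ |x|\le t}t^{-1/\alpha}.\end{aligned}$$
The last integral is a constant times $\ell^{-4/(p-1)}=H(0)$. Add the two estimates. ∎

**Lemma 3.2.** There are constants $C_1,c>0$ such that, for all $z_0,z_1,z,w\in\mathbb R^2$ and $\theta\in[0,1]$,
$$\Psi\big((1-\theta)z_0+\theta z_1\big)\le(1-\theta)(\Psi+C_1H)(z_0)+\theta(\Psi+C_1H)(z_1), \tag{3.1}$$
$$c\,[w]\,|u(z)|^{\frac{p+3}2}\le\delta_w\Psi(z)+C_1\big(H(z-w)+H(z)+H(z+w)\big). \tag{3.2}$$

*Proof.* **Spacelike and null segments.** After a boost, a spacelike segment is horizontal. Then $\Psi$ is convex along it, because $\Psi_{xx}\ge0$. By continuity $\Psi$ is also convex along null segments.

It remains in this case to prove (3.2) for $w=(0,r)$ with $r>0$. Let $z=(t,0)$ and $A=|u(z)|$. Then
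$$\delta_{(0,r)}\Psi(z)\ge\frac r2\int_{|x|\le r/2}T_{00}(t,x)\,dx.$$
If $|u|$ falls to $A/2$ somewhere on this interval, the integral is $\gtrsim\int|u|^{(p+1)/2}|u_x|\gtrsim A^{(p+3)/2}$. Otherwise it is $\gtrsim rA^{p+1}$, and we use $2rA^{(p+3)/2}\le r^2A^{p+1}+A^2$. In both cases
$$r\,|u(z)|^{\frac{p+3}2}\lesssim\delta_{(0,r)}\Psi(z)+|u(z)|^2. \tag{3.3}$$

**Timelike segments.** We may assume $z_0=(0,0)$, $z_1=(L,0)$ with $L>0$, and $0<\theta<1$. We average $\Psi$ over a thin lens around the segment. Let
$$\sigma=\frac{1-\kappa}6,\qquad r(t)=\frac{\sigma t(L-t)}L,\qquad \eta(\xi)=(1-|\xi|)_+^{1/\alpha},\qquad I=\int\eta,$$
$$\psi(t)=\frac1I\int\Psi\big(t,r(t)\xi\big)\,\eta(\xi)\,d\xi .$$
The function $\eta_1(\xi)=\int_{|\xi|}^\infty\xi'\eta(\xi')\,d\xi'$ satisfies $0\le\eta_1\le\eta$. Differentiate twice, and integrate the term containing $r''$ by parts:
$$I\psi''=\int\big(T_{11}+2r'\xi T_{01}+r'^2\xi^2T_{00}\big)\eta\,d\xi+rr''\int T_{00}\,\eta_1\,d\xi\ \ge\ \int(T_{11}-3\sigma T_{00})\,\eta\,d\xi .$$
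Here we used $|r'|\le\sigma$, $|rr''|\le\sigma^2/2$ and $|T_{01}|\le T_{00}$. Integrating against $\min\{(1-\theta)t,\theta(L-t)\}$ over $[0,L]$ gives
$$(1-\theta)\Psi(z_0)+\theta\Psi(z_1)-\psi(\theta L)\ge\frac1{I\sigma}\iint W\Big(T_{11}-\frac{1-\kappa}2T_{00}\Big),$$
where
$$W=\omega(t)\,\eta\Big(\frac x{r(t)}\Big),\qquad \omega(t)=\min\Big\{\frac{(1-\theta)L}{L-t},\frac{\theta L}t\Big\}.$$

Fix $\beta:[0,1]\to[0,1]$ equal to $1$ on $[0,\frac13]$ and to $0$ on $[\frac23,1]$, with $\beta^\alpha$ and $(1-\beta)^\alpha$ Lipschitz. For $t\le2L/3$ we have
$$\omega\le3(1-\theta),\qquad|\omega'|\le2\omega/t,\qquad\sigma t/3\le r\le\sigma t.$$
So Lemma 3.1 applies to $\beta(t/L)W/(3(1-\theta))$, with $C_0$ depending only on $p$. After time reflection, it applies at $z_1$ to $(1-\beta(t/L))W/(3\theta)$. Therefore
$$\psi(\theta L)\le(1-\theta)(\Psi+CH)(z_0)+\theta(\Psi+CH)(z_1).$$
Finally,
$$\psi(t)-\Psi(t,0)=\frac1{2I}\int\delta_{(0,r(t)\xi)}\Psi(t,0)\,\eta(\xi)\,d\xi.$$
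This is nonnegative, which proves (3.1). For $\theta=\frac12$ and $t=L/2$ we have $r=\sigma L/4$, and bounding the integrand below by (3.3) proves (3.2). ∎

Let $\Phi$ be the convex envelope of $\Psi+C_1H$. We claim that
$$\Psi\le\Phi\le\Psi+C_1H. \tag{3.4}$$
The second inequality is trivial. By Carathéodory's theorem [8, §17], $\Phi(z)$ is the infimum of $\sum\theta_i(\Psi+C_1H)(z_i)$ over convex combinations $z=\sum\theta_iz_i$ of at most three affinely independent points. For two points, use (3.1). For three points, the horizontal line through $z$ meets the triangle in a segment whose endpoints lie on edges. Use the convexity of $\Psi$ on that segment, and then (3.1) on those edges. This proves (3.4).

### 3.2. The good set

Let $\Lambda$ be a large constant, fixed in §3.3 in terms of $p$ alone. Write $h(z)=|u(z)|^2$ and
$$Z=\{z:\ H(z)^2+\mathcal M(H^2)(z)\le\Lambda h(z)^2\},\qquad S_z=\{w:\ \delta_w\Phi(z)\le h(z)\}.$$

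**Lemma 3.3.** If $z\in Z$, every ellipse $B\subset S_z$ centred at $0$ has area $\lesssim h(z)^{-(p-1)/2}$.

*Proof.* For $w\in B$, (3.2) and (3.4) give
$$[w]^2\,h(z)^{\frac{p+3}2}\lesssim h(z)^2+H(z+w)^2+H(z-w)^2 .$$
Let $R$ be the smallest null rectangle containing $B$. Since $z\in Z$, the integral of the right side over $B$ is $\lesssim h(z)^2|R|$.

Any two linear forms satisfy $\int_B|\ell_1\ell_2|\gtrsim|B|\max_B|\ell_1|\max_B|\ell_2|$. This follows by mapping $B$ to the unit disc and using compactness. Taking the forms $t\pm x$ gives $\int_B[w]^2dw\gtrsim|B||R|$. Cancel $|R|$. ∎

**Lemma 3.4.** $\displaystyle\int_Zh^{p+1}dz\lesssim|\mathcal K|$.

*Proof.* For $q\in\mathbb R^2$ put
$$\Phi_q(z)=\Phi(z)-q\cdot z-\inf_{z'}\big(\Phi(z')-q\cdot z'\big)\in[0,\infty].$$
Since $\Phi-\Psi$ is bounded and $\nabla\Psi\in\mathcal K$, the function $\Phi_q$ can be finite only if $q\in\mathcal K$.

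Fix $z\in Z$ and write $h=h(z)$. Consider the nonempty compact convex set
$$D_z=\{q:\Phi_q(z)\le h\}=\{q:\ q\cdot w\le\Phi(z+w)-\Phi(z)+h\ \text{ for all }w\}\subset\mathcal K.$$
Its support function is [8, §23]
$$w\mapsto\inf_{\lambda>0}\lambda^{-1}\big(\Phi(z+\lambda w)-\Phi(z)+h\big).$$
Subtracting a supporting affine function of $\Phi$ at $z$ only translates $D_z$. After this subtraction, the infimum is at least $\min\{h,\Phi(z+w)\}$. Hence
$$\max_{q\in D_z}q\cdot w-\min_{q\in D_z}q\cdot w\ge h\qquad\text{for all }w\notin S_z.$$

By John's theorem there are a point $q_z$ and a symmetric matrix $A$ with
$$q_z+A\mathbb B\subset D_z\subset q_z+2A\mathbb B,$$
where $\mathbb B$ is the closed unit disc. It follows that $\{w:|Aw|<h/4\}\subset S_z$. Lemma 3.3 now gives $|\det A|\gtrsim h^{(p+3)/2}$.

If $q\in q_z+\frac12A\mathbb B$, then $q+\frac12A\mathbb B\subset D_z$, and so
$$\Phi_q(z+w)\ge\Phi_q(z)+\tfrac12|Aw|-h.$$
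Thus $\{\Phi_q\le h\}\subset z+\{|Aw|\le4h\}$. This set has area at most $C_2h^{-(p-1)/2}$.

Define the measurable set
$$\Omega=\Big\{(z,q)\in Z\times\mathcal K:\ \Phi_q(z)\le h(z),\ \ \big|\{\Phi_q\le h(z)\}\big|\le C_2h(z)^{-\frac{p-1}2}\Big\}.$$
We have shown that its slice over each $z\in Z$ has area $\gtrsim h(z)^{(p+3)/2}$.

Now fix $q$ with nonempty slice $\Omega^q$, and let $h_*=\sup_{\Omega^q}h$. The slice is contained in the union of the nested sets $\{\Phi_q\le h(z)\}$, $z\in\Omega^q$. Hence $|\Omega^q|\le C_2h_*^{-(p-1)/2}$, and therefore $\int_{\Omega^q}h^{(p-1)/2}dz\le C_2$. By Fubini's theorem,
$$\int_Zh^{p+1}dz\lesssim\iint_\Omega h(z)^{\frac{p-1}2}dz\,dq\le C_2|\mathcal K|.\qquad∎$$

### 3.3. End of the proof

Let
$$\mu_n=(1+|t+x|/n)^{-3/4}(1+|t-x|/n)^{-3/4}.$$
Since $\mu_n\le\sum_\pm(1+|t\pm x|/n)^{-3/2}$, estimate (2.3) and the boundedness of $u$ show that $\int h^{p+1}\mu_n<\infty$.

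Each factor of $\mu_n$ is a one-dimensional $A_1$ weight, uniformly in $n$. By Muckenhoupt's theorem [9, Ch. V], the one-dimensional maximal operator is bounded on $L^r$ with such a weight for every $r>1$. The operator $\mathcal M$ is dominated by the composition of the maximal operators in the two null directions. So it is bounded on $L^r(\mu_n)$, uniformly in $n$. Using $r=\frac{p+1}2$ and then $r=2$,
$$\int_{Z^c}h^{p+1}\mu_n\le\Lambda^{-\frac{p+1}2}\int\big(H^2+\mathcal M(H^2)\big)^{\frac{p+1}2}\mu_n\le C\Lambda^{-\frac{p+1}2}\int h^{p+1}\mu_n ,$$
with $C$ independent of $\Lambda$. Choose $\Lambda$ so that $C\Lambda^{-(p+1)/2}\le\frac12$. Absorb this term, apply Lemma 3.4, and let $n\to\infty$. This gives $\iint|u|^{2p+2}\lesssim E^2-P^2$.

Next, (2.1) gives
$$\frac d{dt}\int(\Psi_x+\Psi_t)(T_{00}-T_{01})\,dx=2\int(T_{00}T_{11}-T_{01}^2)\,dx=\int\Big(\tfrac12|u_t+u_x|^2|u_t-u_x|^2-2F^2\Big)dx.$$
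The integral being differentiated lies in $[0,E^2-P^2]$. This completes (1.2).

The bound in $L_t^{2p+4}L_x^\infty$ follows from $\|u\|_\infty^{p+2}\lesssim\|u\|_{2p+2}^{p+1}\|u_x\|_2$. Hölder's inequality then gives (1.3).

For optimality, fix a real $\varphi\in C_c^\infty$ equal to $1$ on $[-1,1]$. Let $A_k=2^{-k}$ and $L_k=k^{-2}A_k^{-(p+1)}$. Take $u_t(0)=0$ and
$$u(0,x)=\sum_kA_k\,\varphi\big((x-x_k)/L_k\big),$$
with disjoint supports. The energy is finite. On the triangle $|x-x_k|+|t|\le L_k$, the solution is independent of $x$. There it is periodic in $t$, with amplitude $A_k$ and period $cA_k^{-(p-1)/2}=o(L_k)$. Thus, for large $k$,
$$\iint|u|^q\gtrsim_q A_k^qL_k^2=k^{-4}A_k^{q-2p-2},$$
which is unbounded if $q<2p+2$. ∎

## 4. Proof of Theorem 2

Constants may now depend on $u$, and $s$ is always large.

### 4.1. The exterior region

We first recall the boost estimate of [3]. For fixed $U\ge0$, (2.1) gives
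$$\partial_t\big((x+U)T_{00}+tT_{01}\big)=\partial_x\big((x+U)T_{01}+tT_{11}\big).$$
Integrate over $x>t-U$ and use $T_{00}+T_{01}\ge F$ and (1.4). For all $t\ge0$,
$$\int_{x>t-U}\big[(x-t+U)T_{00}+tF\big]dx+\int_0^tt'\,|u_t+u_x|^2(t',t'-U)\,dt'\le C(1+U). \tag{4.1}$$
The mirror image of this estimate also holds.

### 4.2. A damped system

In the variables $(s,y)$, equation (1.1) reads $u_{ss}-u_{yy}+e^{2s}|u|^{p-1}u=0$. Set
$$a=e^{-\kappa s}|u_s|^2,\qquad b=e^{-\kappa s}|u_y|^2,\qquad j=-e^{-\kappa s}u_s\cdot u_y,\qquad V=e^{\gamma s}F,$$
$$r=\tfrac\kappa4e^{-\kappa s}(\partial_s^2-\partial_y^2)|u|^2=\tfrac\kappa2(a-b)-\gamma V .$$
Then $\rho=\frac12(a+b)+V$ and $|j|\le\rho-V$. Direct computation gives
$$2V=\kappa\rho-\kappa b-r,\qquad\gamma\rho=a+(1-\kappa)b-r, \tag{4.2}$$
$$\rho_s+j_y=2V-\kappa\rho=-\kappa b-r,\qquad j_s+\kappa j+\big((1-\kappa)\rho+\kappa b+r\big)_y=0. \tag{4.3}$$

We have $e^{\kappa s}(\rho\mp j)=\frac12|u_s\pm u_y|^2+e^{2s}F$. Also $u_s\pm u_y=(t\pm x)(u_t\pm u_x)$ and $dx\,dt=e^{2s}dy\,ds$. So (2.3) and (4.1), integrated over $1\le U\le e$, yield
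$$\iint_{s\ge2,\ 0\le s\mp y\le1}e^{\kappa s}(\rho\mp j)\,dy\,ds<\infty. \tag{4.4}$$

For smooth weights $f,g$ put
$$X=-f_s-(1-\kappa)g_y,\qquad Y=f_y+g_s-\kappa g.$$
For a smooth cutoff $\chi$ with compact support in $y$, (4.3) gives
$$\begin{aligned}\frac d{ds}\int\chi(f\rho+gj)\,dy={}&\int\chi\big[-X\rho+Yj-(f-g_y)(\kappa b+r)\big]dy\\&+\int\big[\chi_s(f\rho+gj)+\chi_y\big(fj+g(\rho-2V)\big)\big]dy .\end{aligned} \tag{4.5}$$

Terms containing $r$ are small. Suppose $W$ is supported in $|y|\le s$, and that $W$ and its derivatives up to order two are $O(e^{\kappa s/4})$. Integrate by parts twice, using $|u|\lesssim1$ and $e^{-\kappa s}|u_s|\lesssim e^{-\kappa s/2}(1+\rho)$. This gives
$$\Big|\int_{s_0}^{s_1}\!\!\int Wr\,dy\,ds\Big|\lesssim e^{-\kappa s_0/8}+\sum_{i=0,1}e^{-\kappa s_i/2}\int(|W|\rho)(s_i,y)\,dy. \tag{4.6}$$

### 4.3. Gaussian tails

The exponential weights used here are variants of the power weights in [3]. For $|\lambda|\le\kappa/4$, let $\omega\ge0$ solve $\omega(\omega+\kappa)=(1-\kappa)\lambda^2$. Then $\omega\le D\lambda^2$. Take
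$$f=e^{\lambda y-\omega s},\qquad g=\frac{\lambda f}{\omega+\kappa}.$$
Then $X=Y=0$, $|g|\le f/4$ and $f-g_y\ge0$.

Use the cutoff $\chi_0(s-|y|)$, where $\chi_0$ rises smoothly from $0$ to $1$ on $[0,1]$. The last integrand in (4.5) is supported on the two strips in (4.4), where it is $O(e^{\kappa s/4}(\rho\mp j))$. It is therefore integrable. The term containing $b$ has a good sign, and the boundary term at $s_1$ in (4.6) can be absorbed. Hence, uniformly in $\lambda$,
$$\int_{|y|\le s-1}e^{\lambda y}\rho\,dy\le Ce^{D\lambda^2s}.$$
Choosing $\lambda=\pm R/(2Ds)$ gives
$$\int_{R\le|y|\le s-1}\rho\,dy\le Ce^{-R^2/(4Ds)}\qquad(0\le R\le\kappa Ds/2). \tag{4.7}$$
Since $\kappa<1/D$, summing over unit intervals gives
$$\int_{s^{3/5}\le|y|\le s-1}\rho\,dy+\int_{s^{3/5}\le|y|\le2s^{3/5}}e^{\kappa y^2/(4s)}\rho\,dy=O(s^{-\infty}). \tag{4.8}$$

From now on $\chi=\chi_1(y/s^{3/5})$. Here $0\le\chi_1\le1$ is smooth, equals $1$ on $[-1,1]$, and is supported in $[-2,2]$.

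All the weights below, and their derivatives, are $O(s^Ce^{\kappa y^2/(4s)})$ on the support of $\chi$. By (4.6)–(4.8), every term containing $r$ or a derivative of $\chi$ contributes $O(s_0^{-\infty})$ after integration over $[s_0,s_1]$. We call such terms *negligible*.

### 4.4. An almost monotone quantity

Let
$$h=G^{1-\gamma}=(4\pi Ds)^{\frac{1-\kappa}2}e^{\kappa y^2/(4s)},\qquad v=\frac y{2s},$$
$$w=e^{-\kappa s}|u_y+vu_s|^2=b-2vj+v^2a.$$
On the support of $\chi$ we have $|v|\le s^{-2/5}$. Also
$$b\le2w+4v^2\rho,\qquad|j-va|\le\sqrt{2\rho w}. \tag{4.9}$$

Take $f=h$ and $g=-vh$. From $h_y=\kappa vh$ and $h_s=(\frac{1-\kappa}{2s}-\kappa v^2)h$ we get
$$X=\kappa\gamma v^2h,\qquad Y=\Big(2\kappa+\frac{1+\kappa}{2s}+\kappa v^2\Big)vh,\qquad f-g_y=\Big(1+\frac1{2s}+\kappa v^2\Big)h.$$
Substitute for $\gamma\rho$ from (4.2). Up to a multiple of $r$, the first bracket in (4.5) becomes
$$-h\Big[\kappa w+\kappa\Big(\frac1{2s}+v^2\Big)b-\Big(\frac{1+\kappa}{2s}+\kappa v^2\Big)vj\Big]=-h\Big[\kappa w+O\big(s^{-4/5}w+s^{-8/5}\rho\big)\Big]. \tag{4.10}$$
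The last equality uses (4.9).

Put
$$J(s)=\int\chi h(\rho-vj)\,dy=\big(1+O(s^{-2/5})\big)\int\chi h\rho\,dy.$$
Since $s^{-8/5}$ is integrable, (4.5), (4.10) and Gronwall's inequality show that $J$ is bounded and that $\iint\chi hw<\infty$. The same identity then shows that $J(s)$ converges. We define $N\ge0$ by the first limit in
$$\int\chi h\rho\,dy\to\frac{N^\gamma}\gamma,\qquad\delta(S):=\int_S^\infty\!\!\int\chi hw\,dy\,ds\to0. \tag{4.11}$$

### 4.5. Proof that $N\ge|Q|$

Let $q=\operatorname{Im}(\bar uu_s)$. Since $\gamma/(p+1)=\kappa/2$, we have $|q|\le((p+1)V)^{1/(p+1)}a^{1/2}$. Since $\frac\gamma{p+1}+\frac\gamma2=1$, Young's inequality gives $|q|^\gamma\le\gamma\rho$. By Hölder's inequality and $\int G\,dy=1$,
$$\int\chi|q|\,dy\le\Big(\gamma\int\chi h\rho\,dy\Big)^{1/\gamma}\to N.$$
By (4.8), $\int_{s^{3/5}\le|y|\le s-1}|q|\,dy\to0$.

Let $t_s=e^s\cosh(s-1)$. Conservation of charge gives
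$$Q=\int_{|y|\le s-1}q(s,y)\,dy+\int_{|x|\ge t_s-e}\operatorname{Im}(\bar uu_t)(t_s,x)\,dx.$$
By (4.1) and Hölder's inequality, for $R\ge1$ and large $t$,
$$\int_{|x|>t+R}|u||u_t|\,dx\lesssim R^{-2/(p+1)},\qquad\int_{t-3\le|x|\le t+R}|u||u_t|\,dx\le C_R\,t^{-1/(p+1)}.$$
So the second term in the formula for $Q$ tends to zero. Hence $|Q|\le N$.

### 4.6. Proof of (b)

Let $\xi=y/\sqrt s$ and $\nu_s(\varphi)=\int\chi h\rho\,\varphi(\xi)\,dy$. The measure $\nu_s$ has density $\chi s^{\gamma/2}G(1,\xi)^{1-\gamma}\rho(s,\xi\sqrt s)$. It therefore suffices to prove, for $\varphi\in C_c^\infty$, that
$$\nu_s(\varphi)\to\gamma^{-1}N^\gamma\bar\varphi,\qquad\text{where }\bar\varphi=\int\varphi(\xi)\,G(1,\xi)\,d\xi. \tag{4.12}$$

*Slow variation.* Use (4.5) with $(f,g)=(h,-vh)$ and the cutoff $\varphi(\xi)$. The last integrand is
$$s^{-1/2}\varphi'h\big[(1+v^2)j-v(a+b)\big]=-s^{-1/2}\varphi'h\,e^{-\kappa s}(u_y+vu_s)\cdot(u_s+vu_y).$$
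This is $O(s^{-1/2}\chi h\sqrt{\rho w})$. By Cauchy–Schwarz, its absolute value has integral $O(\delta(S)^{1/2})$ over $S\le s\le2S$. Together with (4.10) and (4.11), this gives
$$\sup_{S\le s\le2S}|\nu_s(\varphi)-\nu_S(\varphi)|\to0. \tag{4.13}$$

*Stein's equation.* The function
$$\zeta(\xi)=\frac1{2D\,G(1,\xi)}\int_{-\infty}^\xi\big(\varphi(\xi')-\bar\varphi\big)G(1,\xi')\,d\xi'$$
solves $2D\zeta'-\xi\zeta=\varphi-\bar\varphi$. For large $|\xi|$ it is a multiple of $\int_0^\infty e^{-(2|\xi|\eta+\eta^2)/(4D)}d\eta$. Hence $\zeta^{(n)}=O((1+|\xi|)^{-1-n})$ for each $n\ge0$.

Use (4.5) with $f=0$ and $g=\sqrt s\,h\,\zeta(\xi)$. Up to negligible terms,
$$\frac d{ds}\int\chi gj\,dy=\int\chi\big[(1-\kappa)g_y\rho-\kappa gj+g_sj+\kappa g_yb\big]dy.$$
Here $g_y=h(\zeta'+\frac\kappa2\xi\zeta)=O(h)$ and $g_s=O(s^{-3/10}h)$. By (4.9) and (4.2),
$$gj=\tfrac12\xi\zeta h\big(\gamma\rho-(1-\kappa)b+r\big)+O\big(\sqrt s\,h\sqrt{\rho w}\big).$$
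Now use $1-\kappa-\gamma=-1$, and bound $b$ by (4.9). Up to negligible terms,
$$\frac d{ds}\int\chi gj\,dy=\frac\kappa2\,\nu_s(2D\zeta'-\xi\zeta)+O\Big(s^{-3/10}+\int\chi hw\,dy+\Big(s\int\chi hw\,dy\Big)^{1/2}\Big).$$
Average over $[S,2S]$. The left side contributes $O(S^{-1/2})$, and the error is $o(1)$ by (4.11). So the average of $\nu_s(\varphi-\bar\varphi)$ tends to zero. With (4.11) and (4.13), this proves (4.12), and hence (b).

### 4.7. A local bound, and proof of (a)

For $L\ge1$ let
$$M_L(s)=\sup_{y_1}\frac1L\int_{|y-y_1|\le L}\chi\rho\,dy.$$
Fix $s_1$ and $y_1$. For $s\le s_1$ put $\theta=s_1+L^2-s$ and $k=G(\theta,y-y_1)$. Take $f=k$ and $g=k_y/\kappa$. Since $k_s=-Dk_{yy}$, we have $X=0$ and $Y=-Dk_{yyy}/\kappa$. Up to negligible terms,
$$\frac d{ds}\int\chi\Big(k\rho+\frac{k_y}\kappa j\Big)dy=-\int\chi\Big[(\kappa k-k_{yy})\,b+\frac D\kappa k_{yyy}\,j\Big]dy .$$
With $\tilde k=G(2\theta,y-y_1)$ we have
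$$|k_y|\lesssim\theta^{-1/2}\tilde k,\qquad|k_{yyy}|\lesssim\theta^{-3/2}\tilde k,\qquad|k_{yy}|\le\frac\kappa2k+\frac{k_{yy}^2}{2\kappa k}\le\frac\kappa2k+C\theta^{-2}\tilde k.$$
Also $\int\chi\tilde k\rho\,dy\lesssim M_L(s)$, because $\theta\ge L^2$. Therefore, for $s_1/2\le s_0\le s_1$,
$$\int\chi k\rho\,dy\Big|_{s_1}=\int\chi k\rho\,dy\Big|_{s_0}-\vartheta\int_{s_0}^{s_1}\!\!\int\chi kb\,dy\,ds+O\Big(\frac1L\sup_{[s_0,s_1]}M_L\Big)+O(s_1^{-\infty}) \tag{4.14}$$
for some $\vartheta\in[\frac\kappa2,\frac{3\kappa}2]$. The constants are uniform in $L$ and $y_1$.

Take $s_0=s_1/2$. Then $k(s_0,\cdot)\lesssim s_1^{-1/2}$, and (4.11) gives $\int\chi\rho\,dy\lesssim s^{-(\gamma-1)/2}$. Hence
$$M_L(s_1)\le Cs_1^{-\gamma/2}+\frac CL\sup_{[s_1/2,s_1]}M_L .$$
The function $M_L$ is bounded, by (4.7). For one fixed large $L$ we can multiply by $s_1^{\gamma/2}$, take suprema over bounded intervals, and absorb the last term. This gives $M_L(s)\lesssim s^{-\gamma/2}$ for that $L$. By covering and (4.8),
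$$\sup_{L\ge1}M_L(s)\lesssim s^{-\gamma/2},\qquad\int_I\rho(s,y)\,dy\lesssim s^{-\gamma/2} \tag{4.15}$$
for every unit interval $I\subset[1-s,s-1]$.

Now fix a large time $t$. The segment $|x|\le t-e^5$ is part of the graph $s(y)=\log(t/\cosh y)$, which satisfies $|s'|<1$. On this segment $s-|y|\ge5$, $s\ge\frac12\log t$, and
$$F\,dx=t^{1-\gamma}(\cosh y)^{-\kappa}\,V\,dy.$$
The flux of $(\rho,j)$ through the graph is $\rho-s'j\ge V$, and $\rho_s+j_y\le2\rho$. For $y_1$ on the segment, the energy inequality on a domain of dependence therefore gives
$$\int_{|y-y_1|\le1}V(s(y),y)\,dy\lesssim\int_{|y-y_1|\le3}\rho(s(y_1)-1,y)\,dy\lesssim(\log t)^{-\gamma/2}.$$
The region $|x|\ge t-e^5$ contributes $O(1/t)$ to $\int F\,dx$, by (4.1). Summing, we obtain for every $R\ge0$
$$\int_{|x|\ge t\tanh R}F\,dx\lesssim e^{-\kappa R}\,t^{1-\gamma}(\log t)^{-\gamma/2}+t^{-1}. \tag{4.16}$$
Since $\gamma-1=\frac{p-1}{p+3}<1$, the case $R=0$ proves (a).

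### 4.8. Local rigidity

For $f\in\{\rho,j,b,V,r\}$ write $f^\sigma(s,y)=\sigma^{\gamma/2}f(\sigma+s,y)$. By (4.15), $\rho^\sigma$ is bounded in $L^1_{\rm loc}(\mathbb R^2)$ as $\sigma\to\infty$.

**Lemma 4.1.** Suppose $\sigma_n\to\infty$ and $b^{\sigma_n}\to0$ in $L^1_{\rm loc}$. Then along a subsequence, $\rho^{\sigma_n}$ converges in $L^1_{\rm loc}$ to a constant $c$, and $V^{\sigma_n}\rightharpoonup\kappa c/2$ as measures.

*Proof.* Write $f_n=f^{\sigma_n}$. Define
$$A_n^{p+1}=e^{-\gamma\sigma_n}\sigma_n^{-\gamma/2},\qquad\varepsilon_n^{-2}=e^{2\sigma_n}A_n^{p-1},\qquad\phi_n(s,y)=A_n^{-1}u(\sigma_n+s,y).$$
Then $\varepsilon_n^2=e^{-2\kappa\sigma_n}\sigma_n^{1-\kappa}\to0$. With $\Box=\partial_s^2-\partial_y^2$ we have
$$\varepsilon_n^2\Box\phi_n+e^{2s}|\phi_n|^{p-1}\phi_n=0,$$
$$\rho_n=e^{-\kappa s}\Big(\frac{\varepsilon_n^2}2|\nabla\phi_n|^2+\frac{e^{2s}|\phi_n|^{p+1}}{p+1}\Big),\qquad r_n=\frac\kappa4e^{-\kappa s}\varepsilon_n^2\,\Box|\phi_n|^2.$$

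*Weak limit.* The functions $|\phi_n|^2$ are bounded in $L^1_{\rm loc}$, so $r_n\to0$ in distributions. Also $|j_n|\le\sqrt{2\rho_nb_n}\to0$ in $L^1_{\rm loc}$. By (4.3), a subsequential weak limit of $\rho_n$ has zero gradient, so it is a constant $c$. By (4.2), $V_n\rightharpoonup\kappa c/2$.

*Scales above the wavelength.* Fix $K\ge1$ and a disc $B$. Let a bar denote convolution with a standard mollifier of radius $K\varepsilon_n$. Then $\bar r_n=O(K^{-2})$ in $L^1_{\rm loc}$ for large $n$. Take $\varphi\in C_c^\infty$ equal to $1$ on $B$. By (4.3),
$$\nabla\big(\varphi(\bar\rho_n-c)\big)=\operatorname{div}\mathsf X_n+\mathsf Y_n,$$
where the matrices $\mathsf X_n$ and the vectors $\mathsf Y_n$ have fixed compact support. Moreover $\limsup\|\mathsf X_n\|_{L^1}\le C_BK^{-2}$, while $\mathsf Y_n$ is bounded in $L^1$ and tends to zero in distributions.

Apply $\Delta^{-1}\operatorname{div}$. The operator $\Delta^{-1}\operatorname{div}\operatorname{div}$ is of weak type $(1,1)$, by the Calderón–Zygmund theorem [9, Ch. I]. The operator $\Delta^{-1}\operatorname{div}$ is convolution with a locally integrable kernel, so $\Delta^{-1}\operatorname{div}\mathsf Y_n\to0$ in $L^1(B)$. Hence for each $\eta>0$,
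$$\limsup_n\big|\{z\in B:|\bar\rho_n(z)-c|>\eta\}\big|\le C_B\,\eta^{-1}K^{-2}. \tag{4.17}$$

*The wavelength scale.* We claim that $\rho_n-\bar\rho_n\to0$ locally in measure, for fixed $K$. Fix $M$, and let $\eta_n\to0$ slowly. Call $z\in B$ *regular* if the averages of $\rho_n$ and $b_n$ over the disc $B(z,3K\varepsilon_n)$ are at most $M$ and $\eta_n$ respectively. By Chebyshev's inequality, the other points have measure $O(1/M)+o(1)$.

Let $z_n$ be regular points. The functions $\psi_n(z')=\phi_n(z_n+\varepsilon_nz')$ are bounded in $H^1(B(0,3K))$, and $\partial_y\psi_n\to0$ in $L^2$. Along a subsequence, $z_n\to(s_*,y_*)$ and $\psi_n\to\psi$, weakly in $H^1$ and strongly in $L^{p+1}$. The limit is independent of $y$ and solves
$$\psi_{ss}+e^{2s_*}|\psi|^{p-1}\psi=0.$$
Test the equations for $\psi_n$ and $\psi$ against $\beta\psi_n$ and $\beta\psi$, where $\beta$ is a cutoff. This shows that $\int\beta|\partial_s\psi_n|^2\to\int\beta|\psi_s|^2$. So the convergence is strong in $H^1(B(0,2K))$.

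The energy of the limiting ODE is constant. Hence the average of $|\rho_n-\bar\rho_n|$ over $B(z_n,\varepsilon_n)$ tends to zero. Since the sequence $z_n$ was arbitrary, this holds uniformly over regular points. Apply Fubini's theorem to $\min\{1,|\rho_n-\bar\rho_n|\}$ and let $M\to\infty$. This proves the claim.

Combining the claim with (4.17) and letting $K\to\infty$, we find that $\rho_n\to c$ locally in measure. Finally, for $0\le\varphi\in C_c$, weak convergence and $\rho_n\ge0$ give
$$\int\varphi|\rho_n-c|=\int\varphi(\rho_n-c)+2\int\varphi(c-\rho_n)_+\to0.\qquad∎$$

### 4.9. Proof of (c) and (d)

We use the Koopman–von Neumann lemma: a bounded nonnegative function whose averages over $[S,2S]$ tend to zero itself tends to zero along a set of density one.

By (4.9) and (4.11),
$$\frac1S\int_S^{2S}s^{\gamma/2}\int\chi b\,dy\,ds\lesssim S^{1/2}\big(S^{-1}\delta(S)+S^{-4/5}\big)\to0.$$
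Apply the lemma to $\sum_n2^{-n}\min\{1,\|b^\sigma\|_{L^1([-n,n]^2)}\}$. It gives a set $\Sigma_0$ of density one along which $b^\sigma\to0$ in $L^1_{\rm loc}$.

It remains to identify the constant in Lemma 4.1. Put
$$m(\sigma)=\iint_{[0,1]^2}\rho^\sigma,\qquad m_L(\sigma)=\sigma^{\gamma/2}\int G(L^2,y)\,(\chi\rho)(\sigma,y)\,dy.$$
Both are bounded, by (4.15). By Lemma 4.1, $\rho^\sigma-m(\sigma)\to0$ in $L^1_{\rm loc}$ along $\Sigma_0$.

For $\varphi\in C_c^\infty(\mathbb R)$, the functions $s\mapsto\int\varphi\rho^\sigma dy$ are uniformly Lipschitz on bounded intervals. This follows from $|\rho_s+j_y|\le2\rho$ and (4.15). So the convergence also holds weakly on the line $s=0$. The Gaussian tails in $m_L$ are uniformly small, again by (4.15). Hence for each $L$,
$$m_L(\sigma)-m(\sigma)\to0\quad\text{along }\Sigma_0. \tag{4.18}$$

Now use (4.14) with $y_1=0$, $s_1=\sigma$ and $s_0=(1-\eta)\sigma$, where $0<\eta<\frac12$. Multiply by $\sigma^{\gamma/2}$. The left side is $m_L(\sigma)$, and the error terms are $O(1/L)+o(1)$. By (b) and (4.11), the first term on the right converges to
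$$\frac1\gamma\int G(\eta,\xi)\big(NG(1-\eta,\xi)\big)^\gamma d\xi.$$
This tends to $\mathcal A$ as $\eta\to0$.

In the remaining term use $b\le2w+4v^2\rho$.

* By (4.15), $\int\chi kv^2\rho\,dy\lesssim\theta\sigma^{-2-\gamma/2}$. So $v^2\rho$ contributes $O(\eta^2)+o(1)$.
* We have $k\lesssim(\sigma-s)^{-1/2}$ and $h\gtrsim s^{(\gamma-1)/2}$. By Fubini's theorem, the contribution of $w$ has average $O(\delta(S/2))$ over $\sigma\in[S,2S]$.

Letting $S\to\infty$ and then $\eta\to0$, we get
$$\limsup_{S\to\infty}\frac1S\int_S^{2S}|m_L(\sigma)-\mathcal A|\,d\sigma\le\frac CL.$$
By (4.18) the same bound holds with $m$ in place of $m_L$, for every $L$. Hence $m(\sigma)\to\mathcal A$ along a set $\Sigma\subset\Sigma_0$ of density one. This proves (c).

Since $(p+1)\kappa/2=\gamma$, Lemma 4.1 also gives $(p+1)V^\sigma\rightharpoonup\gamma\mathcal A$ along $\Sigma$. Take $\sigma=\log T$, and recall that $|u|^{p+1}=(p+1)V\,(t^2-x^2)^{-\gamma/2}$. The part of the average in (d) that comes from $|x|\le t\tanh R$ then converges to
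$$\gamma\mathcal A\int_{|\xi|\le\tanh R}(1-\xi^2)^{-\gamma/2}d\xi.$$
By (4.16), the remainder is $O(e^{-\kappa R})+o(1)$. Letting $R\to\infty$ proves (d). ∎
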